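\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Global bounds for the cubic NLS on $\R\times\T$]{Global space-time bounds for the cubic defocusing nonlinear Schr\"odinger equation on the waveguide $\R\times\T$}
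\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solution of the cubic defocusing nonlinear Schr\"odinger equation on $\R\times\T$ with small mass obeys the global-in-time endpoint Strichartz estimate of the linear flow. No regularity or spatial decay is assumed, although the nonlinearity is both mass-critical and long-range. This answers a question of Barron, Christ and Pausader for the global $L^2$ solutions of Takaoka and Tzvetkov. For these solutions, and for finite-energy solutions of any size, we also prove that the distribution of longitudinal frequencies and the masses of the transverse modes converge as $t\to\pm\infty$. The proof uses an interaction Morawetz functional that is bounded on $L^2$, and a normal form based on the time-periodicity of the transverse flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

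We study the long-time behaviour of solutions to
\begin{equation}\label{nls}
\begin{cases}
i\partial_tu+\Delta u=|u|^2u,\\
u(0)=u_0\in L^2(X),
\end{cases}
\qquad X=\R_x\times\T_y,\quad \T=\R/2\pi\Z .
\end{equation}
The flow preserves the mass and, when it is finite, the energy:
\[
M=\int_X|u|^2\,dx\,dy,\qquad E=\int_X\tfrac12|\nabla u|^2+\tfrac14|u|^4\,dx\,dy .
\]

For the defocusing equation with power $q$ on $\R^n\times\T^m$, the local theory is governed by the dimension $n+m$ and the decay by $n$. Large-data scattering in $H^1$ is expected for $1+\frac4n\le q\le 1+\frac4{n+m-2}$. Tzvetkov and Visciglia \cite{TV} proved it for $m=1$ in the interior of this range. Hani and Pausader \cite{HP} reduced the quintic problem on $\R\times\T^2$ to a resonant system, and Cheng, Guo, Yang and Zhao \cite{CGYZ} settled the cubic problem on $\R^2\times\T$. In these results, a global space-time bound comes together with a perturbation theory that is uniform in time.

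Equation \eqref{nls} lies below this range, and it is critical in two ways. At small scales it behaves like the mass-critical equation on $\R^2$, studied by Dodson \cite{D}. At large scales it behaves like the cubic equation on the line, which is long-range. The nonlinearity is therefore not a perturbation on unbounded time intervals, however small the data are.

Takaoka and Tzvetkov \cite{TT} proved the $L^4$ Strichartz estimate on $X$ for bounded times and deduced global wellposedness for small data in $L^2$. Their argument iterates the local theory and gives no decay. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} proved modified scattering for data that are small, smooth and localized in $x$. Following work of Hani--Pausader and Barron \cite{Ba}, Barron, Christ and Pausader \cite{BCP} found the sharp global estimate for the linear flow:
\begin{equation}\label{bcp}
\Big(\sum_{j\in\Z}\|e^{it\Delta}f\|_{L^4([j,j+1]\times X)}^8\Big)^{1/8}\lesssim\|f\|_{L^2}.
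\end{equation}
They raised the question of whether nonlinear solutions satisfy bounds of this type. On the line, Ifrim and Tataru \cite{IT} proved a global $L^6_{t,x}$ bound for the defocusing cubic equation with $L^2$ data; see \cite{IMT} for recent developments. Table \ref{table} lists what is known for \eqref{nls}, together with the results of this paper.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Data & Conclusion & Reference\\
\hline
small in $L^2$ & global existence & \cite{TT}\\
small, smooth, localized & modified scattering & \cite{HPTV}\\
small in $L^2$ & global Strichartz bounds & Theorem \ref{main}\\
small in $L^2$, or any size in $H^1$ & limiting frequency distributions & Theorem \ref{second}\\
\hline
\end{tabular}
\medskip
\caption{Long-time results for \eqref{nls}.}\label{table}
\end{table}

\begin{theorem}[Global space-time bounds]\label{main}
There is $\varepsilon_0>0$ such that, if $\|u_0\|_{L^2}^2\le\varepsilon_0$, the solution of \eqref{nls} satisfies
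\begin{equation}\label{mainest}
\Big(\sum_{j\in\Z}\|u\|_{L^4([j,j+1]\times X)}^8\Big)^{1/8}+\|u\|_{L^6_{t,x}L^2_y(\R\times X)}\lesssim\|u_0\|_{L^2}.
\end{equation}
Moreover, if the supports of $\fa_1,\fa_2\in C^1(\R)$ are at distance at least $1$, then
\begin{equation}\label{mainbil}
\|\fa_1(D_x)u\cdot\fa_2(D_x)u\|_{L^2(\R\times X)}\lesssim\|\fa_1\|_{C^1}\|\fa_2\|_{C^1}\|u_0\|_{L^2}^2 .
\end{equation}
\end{theorem}

The second result covers large data as well. Let $\hat u(t,\xi,k)$, with $(\xi,k)\in\R\times\Z$, be the unitary Fourier transform of $u(t)$.

\begin{theorem}[Limiting frequency distributions]\label{second}
Suppose that $\|u_0\|_{L^2}^2\le\varepsilon_0$, or that $u_0$ is an arbitrary element of $H^1(X)$. Then there are positive measures $\mu^\pm$ on $\R$ and nonnegative sequences $(M_k^\pm)_{k\in\Z}$, each of total mass $M$, such that as $t\to\pm\infty$
\[
\sum_k|\hat u(t,\xi,k)|^2\,d\xi\rightharpoonup\mu^\pm,\qquad
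\sum_k\Big|\int_\R|\hat u(t,\xi,k)|^2\,d\xi-M_k^\pm\Big|\to0 .
\]
The first limit holds against bounded continuous functions. In particular, no mass escapes to infinite frequency.
\end{theorem}

\begin{remark}
Letting the amplitude tend to zero in \eqref{mainest} recovers \eqref{bcp}, so the exponent $8$ cannot be lowered. For solutions independent of $y$, scaling removes the smallness assumption and \eqref{mainest} gives the $L^6$ bound of \cite{IT}. The defocusing sign is necessary, because the focusing equation has line solitons of arbitrarily small mass. Classical modified scattering cannot be expected in the generality of Theorem \ref{second}: on the line it fails for some $H^1$ data \cite{Ch}.
\end{remark}

\begin{remark}
Smallness of the mass is used in an essential way in the proof of Theorem \ref{main}. We do not decide whether large $L^2$ data obey \eqref{mainest} with a constant depending on $M$.
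\end{remark}

The proof starts from the interaction Morawetz method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, in the one-dimensional form due to Planchon--Vega \cite{PV} and Colliander--Grillakis--Tzirakis \cite{CGT}. The idea of cutting off this functional in frequency and removing the resulting errors by a normal form is taken from Ifrim and Tataru \cite{IT}. A recent use of the identity of \cite{PV} at the $L^2$ level in the plane is \cite{W}.

Three difficulties arise on the cylinder that are absent on the line. Every rectangle in $\R\times\Z$ is a resonant quartet. The equation is critical, so no loss is allowed in summing over frequencies. And the solution has no regularity in $y$. We deal with them as follows.

First, we use a single functional, which counts separating pairs of particles minus approaching pairs, as do the functionals of Glimm \cite{G} and Bony \cite{Bo}. It is bounded by $M^2$. Second, we prove a trace inequality for the relative motion of two free waves (Lemma \ref{trace}). It bounds all interactions between separated longitudinal frequencies, resonant or not, by the growth of this functional. Third, for interactions between nearby longitudinal frequencies we divide by $e^{-2\pi i\Omega}-1$, where $\Omega$ is the longitudinal resonance function, rather than by the full resonance function. The transverse flow has period $2\pi$, so the error telescopes in time and no multiplier in $y$ appears. This step is in the spirit of stroboscopic averaging \cite{CCMM}.

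Section \ref{sec2} contains the estimates on one time interval. Section \ref{sec3} proves the Morawetz inequality. Theorems \ref{main} and \ref{second} are deduced in Sections \ref{sec4} and \ref{sec5}.

\subsection{Notation and preliminaries}
Constants in $\lesssim$ are absolute. Constants in $\lesssim_M$ depend on $M$ and are bounded for $M\le1$. The $C^1$ norm includes the supremum norm. Convolutions are in $x$, and ``frequency'' means $x$-frequency unless we say otherwise. We put
\[
S(t)=e^{it\Delta},\qquad \rho_w=\int_\T|w|^2\,dy,\qquad J_n=[2\pi n,2\pi(n+1)],\qquad J_n^*=J_{n-1}\cup J_n\cup J_{n+1}.
\]
A \emph{free wave} is a function $S(t)f$ with $f\in L^2(X)$. Note that
\begin{equation}\label{period}
S(2\pi)=e^{2\pi i\partial_x^2}.
\end{equation}

Let $\delta=10^{-3}$. Choose a nonzero even Schwartz function $\omega_0\ge0$ whose Fourier transform is nonnegative and supported in $[-\delta/2,\delta/2]$. Set $\omega=\omega_0*\jp{\cdot}^{-2}$ and $\theta(s)=\int_0^s\omega$. Then $\theta$ is odd and bounded, $\hat\theta$ and $\hat\omega$ are supported in $[-\delta/2,\delta/2]$, and
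\[
\omega(s)\sim\jp s^{-2},\qquad |\omega^{(j)}|\lesssim_j\omega,\qquad \omega*\omega\lesssim\omega,\qquad \hat\omega\ge0 .
\]
Fix $\psi\in C_c^\infty((-1,1))$ with $\sum_{a\in\Z}\psi(\cdot-a)=1$. Put $\psi_a(\xi)=\psi(\xi/\delta-a)$ and $w_a=\psi_a(D_x)w$. We call $a$ a \emph{window}. Bessel's inequality gives the pointwise bound
\begin{equation}\label{bessel}
\sum_a|w_a|^2\lesssim\omega*|w|^2 .
\end{equation}

For an interval $I$ with $|I|\le2\pi$ we have
\begin{gather}
\|S(t)f\|_{L^4(I\times X)}+\|S(t)f\|_{L^6_{t,x}L^2_y}\lesssim\|f\|_{L^2(X)},\label{str}\\
\|e^{it\partial_y^2}g\|_{L^4(I\times\T)}\lesssim|I|^{1/8}\|g\|_{L^2(\T)}.\label{zyg}
\end{gather}
The $L^4$ bound in \eqref{str} is from \cite{TT}, and the other bound is the Hilbert-valued Strichartz estimate on the line. Estimate \eqref{zyg} follows from Bourgain's embedding $X^{0,3/8}\subset L^4$ \cite{B}.

We use the spaces $U^q(I)$ and $V^2(I)$ adapted to $S(t)$; see \cite{HHK}. The atoms of $U^q$ are the step functions $\sum_i1_{I_i}(t)S(t)f_i$ with $\sum_i\|f_i\|_{L^2}^q\le1$. One has $U^2\subset V^2\subset U^q\subset L^\infty_tL^2$ for $q>2$, and
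\begin{equation}\label{dual}
\Big\|\int_{\inf I}^tS(t-t')F(t')\,dt'\Big\|_{U^2(I)}\lesssim\sup_{\|w\|_{V^2(I)}\le1}\Big|\int_{I\times X}F\bar w\Big| .
\end{equation}
Testing on atoms shows that both norms in \eqref{str} are controlled by the $V^2$ norm.

If $M$ is small, \eqref{nls} has a global solution, with $\|u\|_{L^4(J_n\times X)}\lesssim M^{1/2}$ for every $n$ \cite{TT}. It also has a global solution for every $u_0\in H^1$ \cite{TV}. In both cases the solution depends continuously on the data on bounded time intervals, and Schwartz data give Schwartz solutions.

\section{Estimates on one time interval}\label{sec2}

We write $J=J_0$ and $J^*=J_0^*$. All definitions and estimates carry over to $J_n$ by time translation. Unmarked space-time norms are taken over $J\times X$.

\subsection{Nearby frequencies}
For $a,j\in\Z$ let $T_{a,j}=\{(t,x,y)\in J\times X:|x-2t\delta a-j|\le1\}$, and define
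\[
\|w\|_{Y^q}=\Big(\sum_{a,j}\|w_a\|_{L^4(T_{a,j})}^q\Big)^{1/q}.
\]
If $|a-a'|\le C$, any $x$-translate of $T_{a,j}$ is covered by $O_C(1)$ consecutive sets $T_{a',j'}$. H\"older's inequality therefore gives, uniformly in $h_1,\dots,h_4\in\R$,
\begin{equation}\label{holder}
\sum_{\max|a_i-a_l|\le C}\int_{J\times X}\prod_{i=1}^4|w^i_{a_i}(t,x+h_i,y)|\lesssim_C\|w^1\|_{Y^2}\prod_{i=2}^4\|w^i\|_{Y^6}.
\end{equation}

\begin{lemma}\label{near}
Let $v$ be a free wave and $m_a=\omega*\rho_{v_a}(0,\cdot)$. For intervals $I\subset J$ and times $t\in J$,
\begin{equation}\label{freeze}
\int_I\int_\T|v_a(t,x+2t\delta a,y)|^4\,dy\,dt\lesssim|I|^{1/2}m_a(x)^2,\qquad
(\omega*\rho_{v_a})(t,x+2t\delta a)\sim m_a(x).
\end{equation}
Moreover,
\begin{equation}\label{Y}
\|v\|_{Y^6}^6\lesssim\int_J\int_\R(\omega*\rho_v)^3\,dx\,dt,\qquad
\|w\|_{Y^6}\le\|w\|_{Y^2}\lesssim\|w\|_{V^2}.
\end{equation}
\end{lemma}

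\begin{proof}
By Galilean invariance in $x$, it suffices to prove \eqref{freeze} for the window centred at the origin. On this window, and for $|t|\le2\pi$, the operator $e^{it\partial_x^2}$ is convolution with a kernel bounded by $C\omega$. Hence
\[
|v_a(t,x,y)|\lesssim\int\omega(x-x')\,|e^{it\partial_y^2}v_a(0,x',y)|\,dx' .
\]
Minkowski's inequality, \eqref{zyg} and Cauchy--Schwarz give the first estimate. Taking $L^2_y$ norms instead gives the upper bound in the second, and reversing time gives the lower bound.

Since $|m_a'|\lesssim m_a$, we obtain $\|v\|_{Y^6}^6\lesssim\sum_a\int m_a^3$. The first bound in \eqref{Y} now follows from the second part of \eqref{freeze} and \eqref{bessel}. In the same way, $\|1_IS(t)f\|_{Y^2}^2\lesssim|I|^{1/4}\|f\|_{L^2}^2$. For a step function this gives
\[
\Big\|\sum_i1_{I_i}S(t)f_i\Big\|_{Y^2}^2\lesssim\sum_i|I_i|^{1/4}\|f_i\|_{L^2}^2\lesssim\Big(\sum_i\|f_i\|_{L^2}^{8/3}\Big)^{3/4}.
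\]
Thus $V^2\subset U^{8/3}\subset Y^2$.
\end{proof}

\subsection{Separated frequencies}
We write tensor products in relative coordinates:
\[
(w\otimes z)(t,s,x,y,y')=w(t,x+\tfrac s2,y)\,z(t,x-\tfrac s2,y').
\]
If $w$ and $z$ have frequencies $\xi$ and $\xi'$, then $D_s=-i\partial_s$ has symbol $p=(\xi-\xi')/2$. Put $\gamma(p)=p\jp p^{-1/2}$ and
\[
\cK_I(w,z)=\|\jp s^{-1}\gamma(D_s)(w\otimes z)\|_{L^2(t\in I,\,s,x,y,y')}.
\]
For free waves, the tensor product solves a linear Schr\"odinger equation with $s$-part $2\partial_s^2$. Local smoothing on the line, followed by testing on atoms, gives
\begin{equation}\label{kato}
\cK_I(w,z)\lesssim\|w\|_{U^2(I)}\|z\|_{U^2(I)}.
\end{equation}

A multiplier $\fm(\xi,\xi')$ acts on $w\otimes z$. After a Fourier transform in $x$ and $s$, the weighted space $L^2(\jp s^{-2}ds)$ becomes $H^{-1}$ in $p$, on which $C^1$ functions act boundedly by multiplication. Therefore
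\begin{equation}\label{weight}
\|\jp s^{-1}\fm G\|_{L^2}\lesssim\|\fm\|_{C^1}\|\jp s^{-1}G\|_{L^2}.
\end{equation}
Apply this to $\fm=\gamma(p)^{-1}\sum_{|a-b|>10}\pm|a-b|^{1/2}\psi_a(\xi)\psi_b(\xi')$ and average over the signs. The result is
\begin{equation}\label{cross}
\sum_{|a-b|>10}|a-b|\,\|\jp s^{-1}w_a\otimes w_b\|_{L^2(t\in J)}^2\lesssim\cK_J(w,w)^2 .
\end{equation}

The next lemma is a localized form of the $L^4$ estimate of \cite{TT}, and the sum \eqref{count} below corresponds to their lattice count. Its right side involves only waves that meet near the time interval $J$. This is what will allow us to sum over all time intervals.

\begin{lemma}[Trace inequality]\label{trace}
Let $v,\tilde v$ be free waves, let $\fm$ vanish for $|\xi-\xi'|<\delta$, and let $\Psi=\fm\,(v\otimes\tilde v)$. Then
\[
\big\|\Psi|_{s=0,\,y'=y}\big\|_{L^2(J\times X)}+\big\|(\gamma(D_s)\Psi)|_{s=0}\big\|_{L^2(J\times X\times\T)}\lesssim\|\fm\|_{C^1}\,\cK_{J^*}(v,\tilde v).
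\]
\end{lemma}

\begin{proof}
Let $h(t,s)$ solve $(i\partial_t+2\partial_s^2)h=0$. Put $\Phi=\beta_1(t)\beta_2(s)h$, where $\beta_1\in C_c^\infty(J^*)$ equals $1$ on $J$, and $\beta_2\in C_c^\infty(\R)$ satisfies $\beta_2(0)=1$. Then
\[
(i\partial_t+2\partial_s^2)\Phi=i\beta_1'\beta_2h+4\beta_1\partial_s(\beta_2'h)-2\beta_1\beta_2''h .
\]
Write $\Phi=\iint e^{-it\tau+isp}\hat\Phi(\tau,p)\,d\tau\,dp$, and let $\kappa\in\{0,\frac12\}$. The operator $\jp{D_s}^\kappa\beta(s)\jp{D_s}^{-\kappa}\jp s$ is bounded on $L^2$ for each $\beta\in C_c^\infty$. Hence
\begin{equation}\label{modul}
\iint\jp p^{2\kappa}\Big(1+\frac{(\tau-2p^2)^2}{\jp p^2}\Big)|\hat\Phi|^2\,d\tau\,dp\lesssim\|\jp s^{-1}\jp{D_s}^\kappa h\|_{L^2(J^*\times\R)}^2 .
\end{equation}
Let $N_\kappa(\tau)$ be the integral in $p$ of the reciprocal of the weight on the left:
\[
N_\kappa(\tau)=\int_\R\frac{\jp p^{2-2\kappa}\,dp}{\jp p^2+(\tau-2p^2)^2}.
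\]
Separating the region $2p^2\sim\tau$ from its complement, we find
\[
N_0(\tau)\lesssim1,\qquad N_{1/2}(\tau)\lesssim\jp\tau^{-1/2}\ \ (\tau\ge0),\qquad N_{1/2}(\tau)\lesssim\jp\tau^{-1}\ \ (\tau\le0).
\]
The last two bounds imply
\begin{equation}\label{count}
\sup_{\tau\in\R}\sum_{j\in\Z}N_{1/2}(\tau-j^2/2)\lesssim1 .
\end{equation}
Indeed, let $j_0=\lfloor\sqrt{2\max(\tau,0)}\rfloor$. The terms with $|j|<j_0$ contribute at most $C\sum_{i=1}^{j_0}(ij_0)^{-1/2}$, the terms with $|j|>j_0+1$ at most $C\sum_{i\ge1}i^{-2}$, and at most four terms remain.

We now apply Cauchy--Schwarz in $p$ when $\kappa=0$, and in $(p,j)$ when $\kappa=\frac12$. By Plancherel's theorem in $t$ and \eqref{modul}, solutions $h$ and $h_j$ satisfy
\begin{align}
\|h(t,0)\|_{L^2(J)}&\lesssim\|\jp s^{-1}h\|_{L^2(J^*\times\R)},\label{tr1}\\
\Big\|\sum_je^{-itj^2/2}h_j(t,0)\Big\|_{L^2(J)}^2&\lesssim\sum_j\|\jp s^{-1}\jp{D_s}^{1/2}h_j\|_{L^2(J^*\times\R)}^2 .\label{tr2}
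\end{align}

Take the Fourier transform of $\Psi$ in $x,y,y'$, with dual variables $\Xi,k,k'$. Each component is $e^{-it(\Xi^2/2+k^2+k'^2)}$ times a solution $h$. For the second term in the lemma, apply \eqref{tr1} to each component of $\gamma(D_s)\Psi$. For the first term, fix $\Xi$ and $l=k+k'$. Since $k^2+k'^2=l^2/2+j^2/2$ with $j=k-k'$, we may apply \eqref{tr2}. Finally sum over the remaining variables and use \eqref{weight}. Here the symbol $\fm\jp p^{1/2}/\gamma(p)$ has $C^1$ norm $O(\|\fm\|_{C^1})$, because $\fm$ vanishes near $p=0$.
\end{proof}

Split a product into its balanced and transversal parts,
\[
\cB(w,z)=\sum_{|a-b|\le100}w_az_b,\qquad \cT(w,z)=wz-\cB(w,z),
\]
and define
\[
[w,z]^2=\|\cT(w,z)\|_{L^2}^2+\sum_{|a-b|>10}\|w_az_b\|_{L^2}^2 .
\]
Let $\fa$ be either a multiplier $\fa(D_x)$, with $\|\fa\|$ its $C^1$ norm, or a multiplier $\fa(D_y)$, with $\|\fa\|$ its supremum norm. For general $w,z$ and for a free wave $v$,
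\begin{equation}\label{bracket}
[w,z]\lesssim\|w\|_{L^4}\|z\|_{L^4},\qquad [v,\fa v]\lesssim\|\fa\|\,\cK_{J^*}(v,v).
\end{equation}
The first bound follows from \eqref{bessel}. The second follows from Lemma \ref{trace}, with random signs for the square sum.

\begin{lemma}\label{quartet}
Let $\alpha(t,x)$ be bounded, with frequencies in $[-\delta,\delta]$. Then
\begin{multline*}
\Big|\int_{J\times X}\alpha\,\Big(w^1w^3\,\overline{w^2w^4}-\cB(w^1,w^3)\overline{\cB(w^2,w^4)}\Big)\Big|\\
\lesssim\|\alpha\|_{L^\infty}\big([w^1,w^3][w^2,w^4]+[w^1,w^2][w^3,w^4]\big).
\end{multline*}
\end{lemma}

\begin{proof}
Write $\cB=\cB'+\cT'$, where $\cB'$ contains the terms with $|a-b|\le10$. Orthogonality in $x$ gives $\|\cT'(w,z)\|_{L^2}\lesssim[w,z]$. The terms $\cT\overline{\cT}$, $\cT'\overline{\cT}$ and $\cT\overline{\cT'}$ are thus bounded by the first product on the right.

In $\cB'\overline{\cT}$, the windows of a nonzero term satisfy
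\[
|a_1-a_3|\le10,\qquad |a_2-a_4|>100,\qquad |a_1+a_3-a_2-a_4|\le5 .
\]
It follows that $|a_1-a_2|>10$ and $|a_3-a_4|>10$. Each of the pairs $(a_1,a_2)$ and $(a_3,a_4)$ determines the other up to $O(1)$ choices. Cauchy--Schwarz then gives the second product. The term $\cT\overline{\cB'}$ is symmetric.
\end{proof}

\subsection{Comparison with free waves}
For a solution $u$, let $v^n(t)=S(t-2\pi n)u(2\pi n)$ and $R_n=\|u-v^n\|_{U^2(J_n)}$. Define
\begin{align*}
\cD_n&=\cK_{J_n}(u,u)^2+\int_{J_n}\int_\R(\omega*\rho_u)^3\,dx\,dt,\\
A_n&=R_n^2+\cK_{J_n^*}(v^n,v^n)^2+\int_{J_n}\int_\R(\omega*\rho_{v^n})^3\,dx\,dt .
\end{align*}
The Morawetz functional will control $\sum\cD_n$, and its errors will be controlled by $\sum A_n$.

\begin{proposition}\label{compare}
There is an absolute constant $\varepsilon_1>0$ with the following property. Let $u$ be a solution of mass $M$ such that $(1+M)\|u\|_{L^4(J_n\times X)}^2\le\varepsilon_1$ for $n_0-1\le n\le n_1+1$. Then
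\begin{equation}\label{AD}
\sum_{n=n_0}^{n_1}A_n\lesssim_MM^2+\sum_{n=n_0}^{n_1}\cD_n .
\end{equation}
On each of these intervals $J_n$,
\begin{equation}\label{ubounds}
\|u\|_{U^2}\lesssim M^{1/2},\qquad \|u\|_{Y^6}^6\lesssim A_n,\qquad [u,\fa u]^2\lesssim_M\|\fa\|^2A_n .
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda$ be the largest of the norms $\|u\|_{L^4(J_n\times X)}$. By \eqref{dual}, $R_n\lesssim\|u\|_{L^4(J_n\times X)}^3$. On $J_n$ it follows that $\|v^n\|_{L^4}\lesssim\lambda$, $\|u\|_{L^4}\lesssim M^{1/2}$ and $R_n\lesssim\min(\lambda^3,M^{3/2},M^{1/2})$. Writing $u=v^n+(u-v^n)$ and using \eqref{Y} and \eqref{bracket} gives \eqref{ubounds}.

Denote the second and third terms of $A_n$ by $K_n^2$ and $H_n$. We estimate $R_n$ more precisely by \eqref{dual}. Replacing $|u|^2u$ by $|v^n|^2v^n$ costs $O(\lambda^2R_n)$, which can be absorbed. In $\int|v^n|^2v^n\bar w$, the balanced part is $O(H_n^{1/2})$ by \eqref{holder} and \eqref{Y}. The remainder is $O(\lambda K_n)$ by Lemma \ref{quartet} and \eqref{bracket}. Hence
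\[
R_n^2\lesssim\lambda^2K_n^2+H_n .
\]
Since $\|v^{n+1}-v^n\|_{L^2(X)}\lesssim R_n$, we have $\|u-v^n\|_{U^2(J_n^*)}\lesssim R_{n-1}+R_n+R_{n+1}$. By \eqref{kato} and Young's inequality,
\[
K_n^2\lesssim\sum_{|i-n|\le1}(\cD_i+MR_i^2),\qquad H_n\lesssim\cD_n+R_n^6 .
\]
Therefore $R_n^2\lesssim\sum_{|i-n|\le1}(\cD_i+\varepsilon_1R_i^2)$. Sum over $n$ and absorb. The terms with $i=n_0-1$ and $i=n_1+1$ are $\lesssim_MM^2$. This bounds $\sum R_n^2$, and then $\sum K_n^2$ and $\sum H_n$.
\end{proof}

\section{An interaction Morawetz inequality in $L^2$}\label{sec3}

\begin{proposition}\label{morawetz}
If $M$ is sufficiently small, then $\sum_{n\in\Z}(\cD_n+A_n)\lesssim M^2$.
\end{proposition}

By Proposition \ref{compare}, it suffices to bound $\sum\cD_n$. Since $\cD_n$ is lower semicontinuous under convergence in $C(J_n;L^2)$, we may assume that $u$ is a Schwartz solution.

\subsection{The functional}
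Let $\phi_0$ be smooth, odd and nondecreasing, with $\phi_0(r)=r$ on $[0,1]$ and $\phi_0$ constant on $[2,\infty)$. Put $\phi(r)=\Lambda\phi_0(r/\Lambda)$, where $\Lambda\ge10$ is an absolute constant to be fixed in Lemma \ref{linear}. With $\operatorname{Op}$ denoting Weyl quantization in $(s,p)$, define
\[
\cG(w)=\big\langle\operatorname{Op}\big(\theta(s)\phi(2p)\big)(w\otimes w),\,w\otimes w\big\rangle .
\]
The Calder\'on--Vaillancourt theorem gives
\begin{equation}\label{Gbound}
|\cG(w)|\lesssim_\Lambda\|w\|_{L^2}^4 .
\end{equation}
Write $\frac d{dt}\cG(u)=\cG_{\rm lin}+\cG_{\rm nl}$, according to the two terms in $\partial_tu=i\Delta u-i|u|^2u$.

\begin{lemma}\label{linear}
If $\Lambda$ is large enough, then $\cG_{\rm lin}\gtrsim\|\jp s^{-1}\gamma(D_s)(u\otimes u)\|_{L^2}^2$ at each time.
\end{lemma}

\begin{proof}
Let $G=u\otimes u$. Let $g$ be the smooth odd function with $g(p)^2=4p\phi(2p)$ and $g(p)=\sqrt8\,p$ for $|p|\le\Lambda/2$. Commutation with $2D_s^2$ is exact in the Weyl calculus, so
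\[
\cG_{\rm lin}=\langle\operatorname{Op}(\omega(s)g(p)^2)G,G\rangle .
\]
Up to a normalizing constant, this operator has Fourier kernel $\hat\omega(p-\tilde p)\,g(\frac{p+\tilde p}2)^2$. For $|p-\tilde p|\le1$ write
\[
g\big(\tfrac{p+\tilde p}2\big)^2=g(p)g(\tilde p)+2(p-\tilde p)^2+g(p)g(\tilde p)\,e(p,\tilde p),
\]
with $e=0$ for $|p+\tilde p|\le\Lambda/2$. This is possible because $g$ is linear there. For $|p|\ge\Lambda/8$ we have $|g|\gtrsim\Lambda$ and $|\partial^j\log|g||\lesssim_j\Lambda^{-j}$. Hence $e$ and all its derivatives are $O(\Lambda^{-2})$.

The operator with kernel $\hat\omega(p-\tilde p)e(p,\tilde p)$ therefore has a Weyl symbol that is $O(\Lambda^{-2}\jp s^{-2})$, together with all its derivatives. By Calder\'on--Vaillancourt,
\begin{multline*}
\cG_{\rm lin}=\|\omega^{1/2}g(D_s)G\|_{L^2}^2-2\iint\omega''(x-x')\rho_u(x)\rho_u(x')\,dx\,dx'\\
+O(\Lambda^{-2})\|\jp s^{-1}g(D_s)G\|_{L^2}^2 .
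\end{multline*}
The middle term is nonnegative because $\hat\omega\ge0$. Fix $\Lambda$ so large that the last term is absorbed by the first. Since $\gamma/g$ has finite $C^1$ norm, \eqref{weight} completes the proof.
\end{proof}

\subsection{The nonlinear contribution}
For $\vartheta\in\{\theta,\omega\}$ and a symbol $\sigma(\xi_1,\dots,\xi_6)$, define
\[
\cL[\vartheta,\sigma](w)=\int_{X\times X}\vartheta(x-x')\;\sigma\;(w\bar ww\bar w)(x,y)\,(w\bar w)(x',y') .
\]
Here $\sigma$ acts as a multilinear Fourier multiplier, and $\xi_j$ is the frequency of the $j$th copy of $w$ before conjugation. Put $\eta=\xi_5-\xi_6$. Only the values of $\sigma$ on the set
\begin{equation}\label{Gamma}
\xi_1-\xi_2+\xi_3-\xi_4+\eta=0,\qquad |\eta|\le\delta,
\end{equation}
matter. Integration by parts in $x'$ and \eqref{period} give
\begin{equation}\label{rules}
\cL[\theta,i\eta\sigma]=\cL[\omega,\sigma],\qquad
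\cL[\theta,\sigma](S(2\pi)w)=\cL[\theta,e^{-2\pi i\Omega}\sigma](w),
\end{equation}
where $\Omega=\xi_1^2-\xi_2^2+\xi_3^2-\xi_4^2+\xi_5^2-\xi_6^2$.

In the same notation, with the four copies labelled $1,2,5,6$,
\[
\cG(w)=\int_{X\times X}\theta(x-x')\;\phi(\xi_1-\xi_6)\;(w\bar w)(x,y)\,(w\bar w)(x',y'),
\]
and in this integral $\xi_1-\xi_6=\xi_2-\xi_5$. Since $\theta$ and $\phi$ are odd, the two pairs contribute equally to $\cG_{\rm nl}$. Substitute $-i|u|^2u$ into each copy of the first pair, and express the symbol through the other copy of that pair. After symmetrizing we obtain
\begin{equation}\label{Sigma}
\cG_{\rm nl}=\cL[\theta,i\Sigma](u),\qquad
\Sigma=\phi(\xi_1-\xi_6)+\phi(\xi_3-\xi_6)-\phi(\xi_2-\xi_5)-\phi(\xi_4-\xi_5).
\end{equation}

We use the variables
\[
p=\frac{\xi_1-\xi_3}2,\qquad p'=\frac{\xi_2-\xi_4}2,\qquad z=\frac{\xi_1+\xi_2+\xi_3+\xi_4}4-\frac{\xi_5+\xi_6}2 .
\]
On the set \eqref{Gamma},
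\begin{equation}\label{coords}
\Sigma=\sum_\pm\phi\big(z+\tfrac\eta4\pm p\big)-\sum_\pm\phi\big(z-\tfrac\eta4\pm p'\big),\qquad
\Omega=2(p^2-p'^2)-2z\eta .
\end{equation}
From now on we regard $\Sigma$ and $\Omega$ as given by these formulas.

\begin{lemma}[Division]\label{division}
For $|p|,|p'|,|\eta|\le\frac14$ we can write
\[
\Sigma=\eta+(e^{-2\pi i\Omega}-1)\,\fb+\eta\,\fc ,
\]
where $\fb$ and $\fc$ are smooth functions of $(z,p,p',\eta)$, are bounded together with all their derivatives, and vanish for $|z|\le\Lambda-1$.
\end{lemma}

\begin{proof}
At $\eta=0$, the symbol $\Sigma$ is a double difference:
\begin{equation}\label{double}
\Sigma_0=(p^2-p'^2)\int_0^1\!\!\int_0^1\phi''\big(z-p+r(p+p')+r'(p-p')\big)\,dr\,dr' .
\end{equation}
Put $\Omega_0=2(p^2-p'^2)$. Since $|\Omega_0|\le\frac18$, the quotient $\fb=\Sigma_0/(e^{-2\pi i\Omega_0}-1)$ is smooth. It vanishes unless $\Lambda-1\le|z|\le2\Lambda+1$. The function $\Sigma-\eta-(e^{-2\pi i\Omega}-1)\fb$ therefore has bounded derivatives. It vanishes at $\eta=0$, so it equals $\eta\fc$ with $\fc$ as stated. For $|z|\le\Lambda-1$ the function $\phi$ is linear at all the points in \eqref{coords}, so $\Sigma=\eta$ and $\fc=0$.
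\end{proof}

Let
\[
\chi=\sum_{|a_1-a_3|\le100,\ |a_2-a_4|\le100}\ \prod_{i=1}^4\psi_{a_i}(\xi_i)
\]
be the symbol of $\cB\overline{\cB}$. Lemma \ref{division} applies on its support. With $\cN=\cL[\theta,i\chi\fb]$, the rules \eqref{rules} give
\begin{equation}\label{split}
\cG_{\rm nl}=\cL[\omega,1](u)+E_1+E_2+E_3,
\end{equation}
where
\begin{align*}
E_1&=\cL[\theta,i(1-\chi)\Sigma](u)-\cL[\omega,1-\chi](u),\\
E_2&=\cN(S(2\pi)u)-\cN(u),\\
E_3&=\cL[\omega,\chi\fc](u).
\end{align*}
The first term in \eqref{split} is where the defocusing sign enters. By Cauchy--Schwarz and $\omega*\omega\lesssim\omega$,
\begin{equation}\label{positive}
\cL[\omega,1](u)=\int_X|u|^4\,(\omega*\rho_u)\gtrsim\int_\R\rho_u^2\,(\omega*\rho_u)\gtrsim\int_\R(\omega*\rho_u)^3 .
\end{equation}

\begin{lemma}\label{sextic}
Let $\cL$ be $\cN$ or $\cL[\omega,\chi\fc]$, and let $\|w\|_{U^2(J)},\|\tilde w\|_{U^2(J)}\lesssim M^{1/2}$. Then
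\begin{gather}
\int_J|\cL(w)|\,dt\lesssim M^3,\label{size}\\
\int_J|\cL(w)-\cL(\tilde w)|\,dt\lesssim M\|w-\tilde w\|_{U^2}\big(\|w\|_{Y^6}+\|\tilde w\|_{Y^6}\big)^3 .\label{lip}
\end{gather}
If $v$ is a free wave of mass $M$, then
\begin{equation}\label{far}
\int_J|\cL[\omega,\chi\fc](v)|\,dt\lesssim M\,\cK_J(v,v)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Decompose the six factors into windows $a_1,\dots,a_6$. By \eqref{Gamma} and the definition of $\chi$, only terms with $\max_{i,l\le4}|a_i-a_l|\le110$ and $|a_5-a_6|\le3$ occur. On the corresponding box, expand $\fb$ or $\fc$ in a Fourier series $\sum_{h\in\Z^6}c_he^{ih\cdot\xi}$. The coefficients satisfy $|c_h|\lesssim_N\jp h^{-N}$ uniformly over the boxes, and each exponential merely translates the factors in $x$.

Bound $\vartheta$ by its supremum, sum in $a_5,a_6$ by Cauchy--Schwarz, and apply \eqref{holder}. The time integral of the absolute value of the six-linear form is then at most
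\[
C\,\|w^1\|_{Y^2}\|w^2\|_{Y^6}\|w^3\|_{Y^6}\|w^4\|_{Y^6}\|w^5\|_{L^\infty_tL^2}\|w^6\|_{L^\infty_tL^2},
\]
and any of the first four factors may be the one placed in $Y^2$. Together with \eqref{Y}, this proves \eqref{size} and \eqref{lip}.

For \eqref{far}, note that $\fc$ vanishes on the box unless $|a_i-a_l|>10$ whenever $i\le4<l$. We use the same expansion, the arithmetic--geometric mean inequality, and $\omega(s+h)\lesssim\jp h^2\omega(s)$. The left side of \eqref{far} is then bounded by a constant times
\[
\sum_{|a-b|>10}\int_{J\times X}|v_a|^4\,(\omega*\rho_{v_b})
\lesssim\sum_{|a-b|>10}\int_\R m_a(x)^2\sup_{t\in J}m_b\big(x+2t\delta(a-b)\big)\,dx,
\]
where the inequality is \eqref{freeze}. Since $|m_b'|\lesssim m_b$, the supremum is at most $C|a-b|$ times the integral over $t\in J$. Now use $m_a\lesssim M$ and the second part of \eqref{freeze}. We obtain the bound
\[
M\sum_{|a-b|>10}|a-b|\int_J\int_\R(\omega*\rho_{v_a})(\omega*\rho_{v_b})
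\lesssim M\sum_{|a-b|>10}|a-b|\,\|\jp s^{-1}v_a\otimes v_b\|_{L^2(t\in J)}^2 .
\]
Finally apply \eqref{cross}.
\end{proof}

\subsection{Proof of Proposition \ref{morawetz}}
We estimate the three errors in \eqref{split} on $J_n$, using \eqref{ubounds} throughout.

\smallskip
\emph{The term $E_1$.} Lemma \ref{quartet} with $\alpha=\omega*\rho_u$ bounds the integral of $\cL[\omega,1-\chi](u)$ by $CMA_n$. The four terms of $\Sigma$ in \eqref{Sigma} are alike, so we consider $\phi(\xi_1-\xi_6)$. Decompose the sixth factor into windows $b$. For $\xi_6$ in the support of $\psi_b$, expand
\[
\phi(\xi_1-\xi_6)=\sum_{h\in\Z}\phi_{b,h}(\xi_1)e^{ih\xi_6},\qquad \|\phi_{b,h}\|_{C^1}\lesssim\jp h^{-2}.
\]
The term with indices $(b,h)$ has the form treated in Lemma \ref{quartet}, with $w^1=\phi_{b,h}(D_x)u$, $w^2=w^3=w^4=u$, and
\[
\alpha_{b,h}(t,x)=\int_X\theta(x-x')\,u(t,x',y')\,\overline{u_b(t,x'-h,y')}\,dx'\,dy' .
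\]
The frequencies of $\alpha_{b,h}$ lie in $[-\delta,\delta]$, and only the windows of $u$ within distance $3$ of $b$ contribute to it. Hence, uniformly in $h$,
\[
\sum_b\|\alpha_{b,h}\|_{L^\infty(J_n\times\R)}\lesssim\sum_b\|u_b\|_{L^\infty_tL^2}^2\lesssim\|u\|_{U^2(J_n)}^2\lesssim M .
\]
The middle inequality is clear for atoms, and so holds on $U^2$. Summing in $b$ and $h$ gives
\[
\Big|\int_{J_n}E_1\,dt\Big|\lesssim MA_n .
\]

\smallskip
\emph{The term $E_2$.} For $t\in J_n$,
\[
u(t+2\pi)-S(2\pi)u(t)=(u-v^n)(t+2\pi)-S(2\pi)(u-v^n)(t).
\]
This function has $U^2(J_n)$ norm $O(R_n+R_{n+1})$. We apply \eqref{lip} to $w(t)=u(t+2\pi)$ and $\tilde w(t)=S(2\pi)u(t)$. By \eqref{Y} and \eqref{ubounds}, the sixth powers of their $Y^6$ norms are $O(A_n+A_{n+1})$. Therefore
\[
\int_{J_n}E_2\,dt=\int_{J_{n+1}}\cN(u)\,dt-\int_{J_n}\cN(u)\,dt+O\big(M(A_n+A_{n+1})\big).
\]
The main terms telescope in $n$, and by \eqref{size} the two terms that survive are $O(M^3)$.

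\smallskip
\emph{The term $E_3$.} Replace $u$ by $v^n$ using \eqref{lip}, and then apply \eqref{far}. This gives $\int_{J_n}|E_3|\,dt\lesssim MA_n$.

\smallskip
Now integrate $\frac d{dt}\cG(u)$ over $J_{n_0}\cup\dots\cup J_{n_1}$. We use \eqref{Gbound}, Lemma \ref{linear}, \eqref{positive}, the three error bounds, and $A_{n_1+1}\lesssim M^2$. Together with \eqref{AD}, they give
\[
\sum_{n=n_0}^{n_1}\cD_n\lesssim M^2+M\sum_{n=n_0}^{n_1}A_n\lesssim M^2+M\sum_{n=n_0}^{n_1}\cD_n .
\]
The sums are finite, so for small $M$ the last term can be absorbed. Letting $n_0\to-\infty$ and $n_1\to\infty$ completes the proof. \qed

\section{Global space-time bounds}\label{sec4}

We prove Theorem \ref{main}. Let $\varepsilon_0\le1$ be so small that Proposition \ref{morawetz} applies for $M\le\varepsilon_0$, and assume $M>0$.

\smallskip
\emph{Step 1: the bilinear estimate.} On $J_n$, write $u=v^n+(u-v^n)$. Apply Lemma \ref{trace} with $\fm=\fa_1(\xi)\fa_2(\xi')$ to the free part, and the $L^4$ estimate to the other terms. This gives
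\[
\|\fa_1(D_x)u\cdot\fa_2(D_x)u\|_{L^2(J_n\times X)}^2\lesssim\|\fa_1\|_{C^1}^2\|\fa_2\|_{C^1}^2A_n .
\]
Summing in $n$ proves \eqref{mainbil}.

\smallskip
\emph{Step 2: a first $L^6$ bound.} Let $v=v^n$. Take a smooth dyadic partition of unity $1=\sum_{N\ge1}\varphi_N(p)$, with $\varphi_1$ supported in $|p|\le2$ and $\varphi_N$ supported in $N/2\le|p|\le2N$ for $N\ge2$. Put
\[
G_N(t,x)=\big\|\big(\varphi_N(D_s)(v\otimes v)\big)|_{s=0}\big\|_{L^2_{y,y'}},\qquad \Theta^2=\sum_{N\ge2}NG_N^2 .
\]
Then $\rho_v\le\sum_NG_N$. Writing $\varphi_N(D_s)$ as a convolution in $s$ shows that $G_1\lesssim\omega*\rho_v$ and $G_N\lesssim NM$. Hence
\[
\rho_v\lesssim\omega*\rho_v+\sum_{N\ge2}\min(NM,N^{-1/2}\Theta)\lesssim\omega*\rho_v+M^{1/3}\Theta^{2/3}.
\]
Apply the second bound of Lemma \ref{trace} with $\fm=\sum_{N\ge2}\pm N^{1/2}\varphi_N/\gamma$, and average over the signs. This gives $\int_{J_n}\int\Theta^2\lesssim A_n$, and so $\int_{J_n}\int\rho_v^3\lesssim A_n$. By \eqref{str}, replacing $v$ by $u$ costs $O(R_n^6)$. Summing in $n$,
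\begin{equation}\label{L6crude}
\int_\R\int_\R\rho_u^3\,dx\,dt\lesssim M^2 .
\end{equation}

\smallskip
\emph{Step 3: rescaling.} For a positive integer $K$, the function $Ku(K^2t,Kx,Ky)$ solves \eqref{nls} on the same cylinder. Its mass is $KM$, and for it the left side of \eqref{L6crude} is multiplied by $K^3$. Choose $K=\lfloor\varepsilon_0/M\rfloor$ and apply \eqref{L6crude} to the rescaled solution. We obtain
\begin{equation}\label{L6}
\int_\R\int_\R\rho_u^3\,dx\,dt\lesssim K^{-3}(KM)^2\lesssim M^3,
\end{equation}
which is the $L^6_{t,x}L^2_y$ bound in \eqref{mainest}.

\smallskip
\emph{Step 4: the $\ell^8L^4$ bound.} On $J_n$, the decomposition $u^2=\cT(u,u)+\cB(u,u)$ and \eqref{holder} give
\[
\|u\|_{L^4}^4\lesssim[u,u]^2+M^{1/2}\|u\|_{Y^6}^3 .
\]
By \eqref{bracket} and \eqref{ubounds}, $[u,u]^2\lesssim\min(M^2,A_n)$. By \eqref{Y}, $\|u\|_{Y^6}^6\lesssim\int_{J_n}\int\rho_u^3+R_n^6$. Since $R_n\lesssim M^{3/2}$, it follows that
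\[
\|u\|_{L^4(J_n\times X)}^8\lesssim M^2A_n+M\int_{J_n}\int_\R\rho_u^3 .
\]
By Proposition \ref{morawetz} and \eqref{L6}, the sum over $n$ is $O(M^4)$. This completes the proof. \qed

\section{Limiting frequency distributions}\label{sec5}

We prove Theorem \ref{second} as $t\to+\infty$; the other direction follows by time reversal. In this section, constants may depend on the solution.

\begin{lemma}\label{summable}
Under either hypothesis of Theorem \ref{second}, $\|u\|_{L^4(J_n\times X)}\to0$ as $n\to\infty$, and $\sum_{n\ge n_0}A_n<\infty$ for some $n_0$.
\end{lemma}

\begin{proof}
For small mass, this follows from Theorem \ref{main} and Proposition \ref{morawetz}.

For $u_0\in H^1$, take $\phi(r)=r$ in the definition of $\cG$. This is the classical interaction Morawetz action, and $|\cG(u)|\lesssim\|u\|_{L^2}^3\|\partial_xu\|_{L^2}\lesssim1$. In the computations of Section \ref{sec3} we now have $e=0$ and $\Sigma=\eta$. For Schwartz solutions they give
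\[
\frac d{dt}\cG(u)\ge8\|\omega^{1/2}D_s(u\otimes u)\|_{L^2}^2+\cL[\omega,1](u).
\]
By \eqref{weight}, \eqref{positive} and approximation in $H^1$, we conclude that $\sum_n\cD_n<\infty$.

The local conservation of mass and the $H^1$ bound show that $\omega*\rho_u$ is Lipschitz in $(t,x)$. Since this function belongs to $L^3(\R^2)$, we have $\|\omega*\rho_u(t)\|_{L^\infty}\to0$. The Gagliardo--Nirenberg inequality on the sets $[j,j+1]\times\T$ then gives
\[
\|u(t)\|_{L^4}^4\lesssim\|\omega*\rho_u(t)\|_{L^\infty}\|u(t)\|_{H^1}^2\to0 .
\]
Thus Proposition \ref{compare} applies for all large $n$, and \eqref{AD} proves the claim.
\end{proof}

Let $\fa$ be a real multiplier of one of two types:
\begin{enumerate}
\item[(i)] $\fa=\fa(\xi)$, with its derivatives of orders $0$ to $100$ bounded by $1$;
\item[(ii)] $\fa=\fa(k)$, with $|\fa|\le1$.
\end{enumerate}
We claim that $\langle\fa u(t),u(t)\rangle$ converges as $t\to\infty$, uniformly over all such $\fa$.

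Write $\cQ[\sigma](w)=\int_X\sigma\,w\bar ww\bar w$, with $\sigma$ acting as a multiplier. Let $\fa_j$ be the value of $\fa$ at the frequency of the $j$th copy. Then
\[
\frac d{dt}\langle\fa u,u\rangle=\cQ[\sigma](u),\qquad \sigma=\tfrac i2(\fa_1-\fa_2+\fa_3-\fa_4).
\]
Take $n$ large. By Lemma \ref{quartet} and \eqref{ubounds}, the integral of $\cQ[(1-\chi)\sigma](u)$ over $J_n$ is $O(A_n)$. In $\cQ[\chi\sigma]$ we may replace $u$ by $v^n$ with an error $O(A_n)$, by the window expansion in the proof of Lemma \ref{sextic}. In case (ii), the multiplier $\fa(D_y)$ is placed on one factor. It does not increase $\rho$ or the $U^2$ norm, so \eqref{Y} gives the same bounds as before. Therefore
\begin{equation}\label{incr}
\langle\fa u,u\rangle\Big|_{2\pi n}^{2\pi(n+1)}=\int_{J_n}\cQ[\chi\sigma](v^n)\,dt+O(A_n).
\end{equation}

Let $\Omega_0=2(p^2-p'^2)$ and $\Omega_y=k_1^2-k_2^2+k_3^2-k_4^2$, so that
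\[
\cQ[\sigma](S(t)f)=\cQ[e^{-it(\Omega_0+\Omega_y)}\sigma](f).
\]
For $t\in[0,2\pi]$ define
\[
\sigma_t=\frac{\sigma}{e^{-2\pi i\Omega_0}-1}\quad\text{in case (i)},\qquad
\sigma_t=\sigma\,\frac{1-e^{it\Omega_0}}{e^{-2\pi i\Omega_0}-1}\quad\text{in case (ii)},
\]
and put $B(f)=\int_0^{2\pi}\cQ[\chi\sigma_t](S(t)f)\,dt$. On the support of $\chi$, both symbols are smooth in the longitudinal frequencies. In case (i) this follows from \eqref{double}, with $\fa$ in place of $\phi$. By \eqref{period},
\begin{equation}\label{cob}
B(S(2\pi)f)-B(f)=\int_0^{2\pi}\cQ[\chi\sigma](S(t)f)\,dt .
\end{equation}
In case (ii) the computation produces an additional term with symbol $-\chi\sigma\int_0^{2\pi}e^{-it\Omega_y}\,dt$, and this term vanishes. Indeed, the integral is zero when $\Omega_y\neq0$. When $\Omega_y=0$, the relation $k_1+k_3=k_2+k_4$ forces $\{k_1,k_3\}=\{k_2,k_4\}$, and so $\sigma=0$.

Let $f_n=u(2\pi n)$. Then $\|f_{n+1}-S(2\pi)f_n\|_{L^2}\lesssim R_n$. The window expansion, \eqref{holder} and \eqref{Y} give
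\[
|B(f_n)|\lesssim A_n^{1/2},\qquad |B(f_{n+1})-B(S(2\pi)f_n)|\lesssim A_n+A_{n+1}.
\]
By \eqref{incr} and \eqref{cob}, the sequence $\langle\fa f_n,f_n\rangle-B(f_n)$ has increments $O(A_n+A_{n+1})$. Lemma \ref{summable} shows that it converges and that $B(f_n)\to0$. The oscillation of $\langle\fa u,u\rangle$ on $J_n$ is $O(\|u\|_{L^4(J_n\times X)}^3)$, which also tends to zero. All these bounds are uniform in $\fa$, so the claim follows.

In case (ii), the claim says that the sequence $\big(\int|\hat u(t,\xi,k)|^2\,d\xi\big)_k$ is Cauchy in $\ell^1$ as $t\to\infty$. In case (i), it says that the measures $\sum_k|\hat u(t,\xi,k)|^2\,d\xi$ converge against smooth test functions. Apply the uniformity to a fixed multiple of a smooth cutoff to $|\xi|\ge R$, with $R\ge1$. This shows that the measures are tight as $t\to\infty$. Hence they converge against bounded continuous functions. Both limits have total mass $M$, and Theorem \ref{second} is proved. \qed

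\end{document}
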